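\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{esint}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\expec}[1]{\langle #1 \rangle}
\newcommand{\Expec}[1]{\Big\langle #1 \Big\rangle}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}

\title{Optimal variance estimate and convergence rates in stochastic homogenization of general convex functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction, setting, and main results}

\subsection{Introduction}

Let $W(x,\xi)$ be a stationary ergodic random integrand that is convex in $\xi$ and grows like $|\xi|^p$. Dal Maso and Modica \cite{DM} proved that the functionals
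$$
I_\e(u)=\int_D W\Big(\frac{x}{\e},\nabla u\Big)
$$
almost surely $\Gamma$-converge to a deterministic functional $I_0(u)=\int_D W_{hom}(\nabla u)$; see \cite{AML} for $p=1$. In practice $W_{hom}$ is replaced by the value $W^L_{hom}$ of a cell problem on a torus of side length $L$. This creates a random error, measured by the variance of $W^L_{hom}$, and a systematic error, the difference between its expectation and $W_{hom}$.

\medskip

For quadratic integrands both errors are well understood. Gloria and Otto showed that the variance is of order $L^{-d}$, as for an average of independent variables, first on the lattice \cite{GO11} and then in the continuum, see \cite{GO}. The latter article is our starting point. We refer to \cite{GNO} for the systematic error, to \cite{AKM} for an account of the linear theory, and to \cite{AKL} for the dependence on the ellipticity contrast.

Beyond the linear case, Armstrong and Smart \cite{AS} obtained an algebraic rate for uniformly convex integrands with bounded second derivatives, see also \cite{AM}. Fischer and Neukamm \cite{FN} proved optimal rates for uniformly monotone Lipschitz operators. Clozeau and Gloria \cite{CG} reached optimal rates for non-degenerate operators of $p$-growth, in a range of exponents $p\ge2$ that depends on the dimension. All these works assume quantitative forms of strict convexity and of smoothness. They do not cover the $p$-Laplacian $a(x)|\nabla u|^p$ for $p\ne2$, nor integrands with corners or flat pieces, such as those produced by plasticity or by relaxation.

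Nor do they cover the weighted total variation $a(x)|\nabla u|$, for which $W_{hom}$ is the effective tension of minimal hypersurfaces in a random medium. For $d=2$ this is a form of first-passage percolation, where rates are due to Kesten \cite{K93} and Alexander \cite{A}. For $d\ge3$ the problem goes back to Kesten \cite{K87}. Its random error has been estimated, see for instance \cite{BR}, but we know of no rate for the systematic error in a general direction.

\medskip

In this article we show that convexity and growth bounds are enough. We consider media built locally from independent variables, like the Poisson ensemble of \cite{GO}. For every convex integrand of $p$-growth with $p>1$, scalar or vectorial, in any dimension $d\ge2$, we prove that the variance has the optimal order $L^{-d}$ and that the systematic error is at most of order $L^{-d/(d+1)}$. Neither exponent depends on the integrand. We also obtain algebraic rates for $p=1$ and for boundary value problems. An example shows that no algebraic rate holds in general if convexity is weakened to quasiconvexity.

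In this generality there is no linearized equation, minimizers need not be unique, and the homogenized problem offers no regularity theory to borrow from. We use the following device instead. Let $u$ be a minimizer in the medium $X$, and let $Y$ be a feature of $u$ that has small entropy. By modifying the medium at few places, one obtains a new medium $X'$ with the same law that is \emph{independent} of $Y$. By convexity, the conditional expectation of $u$ given $X'$ is a good competitor in the new medium, and the feature $Y$ has been averaged out of it. If $Y$ is the set where the energy of $u$ concentrates, this competitor beats the minimum unless such concentrations are very rare. This gives a moment bound, and hence the variance estimate. If $Y$ is a coarse description of the boundary values of $u$ on a cube, the competitor has nearly affine boundary values. This gives the systematic error.

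Several ingredients are classical. The new medium comes from Marton's coupling \cite{M}. Bounding the bias of a data-dependent choice by its information content is an idea from statistics \cite{RZ,XR}. That fluctuations, counting and convexity control a systematic error is the principle behind Alexander's theorem \cite{A} on paths. The regularity we need comes from Widman's hole filling \cite{W}.

\subsection{Setting}

We fix $d\ge2$, $n\ge1$, $1\le p<\infty$ and $0<\lambda\le1$. Functions $u,\phi,\dots$ take values in $\R^n$. We write $Q_L=(0,L)^d$, and we call $\square_z=z+[0,1)^d$, $z\in\Z^d$, a cell. Sets of cells are identified with their unions.

\begin{definition}\label{D1}
\mbox{}\\
{\sc Space of integrands}. Let $\Omega$ be the space of all $W\colon\R^d\times\R^{n\times d}\to\R$ that are measurable in $x$, convex in $\xi$, and satisfy
\begin{equation}\label{growth}
\lambda|\xi|^p\le W(x,\xi)\le 1+|\xi|^p.
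\end{equation}
It carries the $\sigma$-algebra generated by the maps $W\mapsto\int_BW(\cdot,\xi)$, with $B$ a bounded Borel set.

\smallskip

{\sc Cell formulas}. For $L\in\mathbb N$ and $\xi\in\R^{n\times d}$ we set
\begin{eqnarray}
W^L_{hom}(\xi)&:=&\inf\Big\{\fint_{Q_L}W(x,\xi+\nabla\phi)\ \Big|\ \phi\in W^{1,p}_{loc}(\R^d)\mbox{ is $L\Z^d$-periodic}\Big\},\label{per}\\
W^L_{Dir}(\xi)&:=&\inf\Big\{\fint_{Q_L}W(x,\xi+\nabla\phi)\ \Big|\ \phi\in W^{1,p}_0(Q_L)\Big\}.\label{dir}
\end{eqnarray}

{\sc Local energy}. For a function $u$ we set $e_z(u):=\int_{\square_z}(1+|\nabla u|^p)$.
\end{definition}

The usual two-sided growth condition of order $p$ reduces to \eqref{growth} after adding a constant to $W$ and multiplying by another. Convexity and \eqref{growth} imply
\begin{equation}\label{lip}
|W(x,\xi)-W(x,\xi')|\le C(p)(1+|\xi|+|\xi'|)^{p-1}|\xi-\xi'|.
\end{equation}

\begin{definition}\label{D2}
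\mbox{}\\
{\sc Ensemble}. Let $X=\{X_z\}_{z\in\Z^d}$ be independent and identically distributed, with values in a standard Borel space, and let $R\in\mathbb N$. We consider a measurable map $X\mapsto W\in\Omega$ that commutes with integer shifts and such that the restriction of $W$ to $\square_z$ depends only on the $X_y$ with $|y-z|_\infty\le R$. The expectation is denoted by $\expec{\cdot}$.

\smallskip

{\sc Periodized ensemble}. The $L$-periodized ensemble is obtained by applying the same map to the periodic extension of $\{X_z\}_{z\in\Z^d\cap[0,L)^d}$. We always evaluate $W^L_{hom}$ in the $L$-periodized ensemble, and $W^L_{Dir}$ in the original one.

\smallskip

{\sc Homogenized integrand}. By subadditivity we may define
$$
W_{hom}(\xi):=\lim_{L\uparrow\infty}\expec{W^L_{Dir}(\xi)}=\inf_L\,\expec{W^L_{Dir}(\xi)}.
$$
This function is convex and satisfies \eqref{growth}.

\smallskip

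{\sc Corrector}. For $p>1$ and in the $L$-periodized ensemble, the corrector $\phi$ is the minimizer in \eqref{per} with mean zero and with the least value of $\int_{Q_L}|\nabla\phi|^p$.
\end{definition}

The corrector is unique because $L^p$ is uniformly convex. It is measurable, being the limit as $\kappa\downarrow0$ of the unique minimizers for $W(x,\xi+\nabla\phi)+\kappa|\nabla\phi|^p$. By uniqueness it is \emph{stationary}, that is, $\phi(X_{\cdot+z};x)=\phi(X;x+z)$ for $z\in\Z^d$. By \eqref{lip} and separability, all infima below may be taken over countable sets, so that they are measurable and almost minimizers can be selected measurably.

\begin{remark}
Let $X_z$ be the configuration of a Poisson point process in $\square_z$, shifted to $\square_0$. Let $W$ equal one convex integrand on the union of the unit balls around the points, and another one elsewhere. This fits Definition~\ref{D2}. The choice $\lambda|\xi|^2$ and $|\xi|^2$ with $n=1$ gives the Poisson ensemble of \cite{GO}, and then $W^L_{hom}(\xi)=\xi\cdot a^L_{hom}\xi$.
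\end{remark}

Unless stated otherwise, $C$ and the constant in $\lesssim$ depend only on $d,n,p,\lambda,R$. The entropy of a random variable $Y$ with countably many values is $H(Y):=-\sum_y\mathbb P(Y=y)\log\mathbb P(Y=y)$. Independence enters our estimates through the next lemma.

\begin{lemma}\label{L1}
The following holds for the ensemble and for each of its periodizations. In the latter case, sets and cells are taken on the torus.

\smallskip

{\sc Spectral Gap Estimate}. Let $U$ be a bounded Borel set and let $\zeta$ be the infimum of $\int_UW(x,\nabla v)$ over a deterministic set of functions $v\in W^{1,p}_{loc}$. If $u$ is a random element of this set with $\int_UW(x,\nabla u)\le\zeta+1$, then
\begin{equation}\label{SG}
\expec{(\zeta-\expec{\zeta})^2}\lesssim\Expec{\sum_{z:\ \square_z\cap U\neq\emptyset}e_z(u)^2}.
\end{equation}

{\sc Decoupling}. Let $Y$ be a function of finitely many of the $X_z$, with countably many values and $H(Y)<\infty$. On an extension of the probability space there is a family $X'$ that has the law of $X$, is independent of $Y$, and whose integrand $W'$ satisfies
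\begin{equation}\label{dec}
\Expec{\int_{Z}|W'(x,\nabla u)-W(x,\nabla u)|}\lesssim H(Y)^{\frac12}\Expec{\sum_{\square_z\subset Z}e_z(u)^2}^{\frac12}
\end{equation}
for every function $u=u(X)$ and every finite set of cells $Z=Z(X)$.
\end{lemma}

\subsection{Main results}

Our main theorem covers all convex integrands of superlinear growth in $\Omega$.

\begin{theorem}\label{T1}
Let $p>1$. Then for all $L\in\mathbb N$ and $\xi\in\R^{n\times d}$
\begin{equation}\label{T1.a}
\Expec{\big(W^L_{hom}(\xi)-\expec{W^L_{hom}(\xi)}\big)^2}\le C(1+|\xi|^{p})^2L^{-d}
\end{equation}
and
\begin{equation}\label{T1.b}
\big|\expec{W^L_{hom}(\xi)}-W_{hom}(\xi)\big|+\big|\expec{W^L_{Dir}(\xi)}-W_{hom}(\xi)\big|\le C(1+|\xi|^p)L^{-\frac{d}{d+1}}.
\end{equation}
\end{theorem}

The exponent in \eqref{T1.a} is optimal already for quadratic integrands, see \cite{N}. We do not know whether the exponent in \eqref{T1.b} is optimal in the class $\Omega$. For the Dirichlet formula one expects a boundary layer of order $L^{-1}$ even in the linear case. For the periodic formula, better rates are known in the uniformly elliptic setting \cite{GNO,FN}.

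Both parts of Theorem~\ref{T1} rest on a moment bound for the gradient of the corrector.

\begin{proposition}\label{P1}
Let $p>1$. There is an exponent $q=q(d,n,p,\lambda)>2$ such that for all $L$ and $\xi$ the corrector satisfies
$$
\Expec{\Big(\int_{\square_0}|\nabla\phi|^p\Big)^q}^{\frac1q}\le C(1+|\xi|^p).
$$
\end{proposition}

For linear growth the energy can concentrate on hypersurfaces, and our exponents are smaller.

\begin{theorem}\label{T2}
Let $p=1$. There is $\gamma=\gamma(d,n,\lambda)>0$ such that \eqref{T1.a} holds with $L^{-\gamma}$ in place of $L^{-d}$, and \eqref{T1.b} holds with $L^{-\frac{\gamma}{d+1}}$ in place of $L^{-\frac d{d+1}}$. If $n=1$, one may take $\gamma=d-1$.
\end{theorem}

In particular, the cell formulas for the effective tension of minimal surfaces in $\R^3$ converge at rate $L^{-1/2}$ in every direction. For $d=2$ our exponent $\frac13$ is weaker than the exponent $\frac12$ known, up to a logarithm, in first-passage percolation \cite{A}.

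We next turn to boundary value problems.

\begin{theorem}\label{T3}
Let $p\ge1$, let $D$ be a bounded Lipschitz domain, and let $f\in C^2_c(\R^d)$. Denote by $m_\e$ and $m_0$ the infima of $I_\e$ and $I_0$ on $f+W^{1,p}_0(D)$. There is $\alpha=\alpha(d,n,p,\lambda,D)>0$ such that for $0<\e\le1$
\begin{equation}\label{T3.a}
\expec{|m_\e-m_0|}\le C\e^\alpha.
\end{equation}
Suppose in addition that $p>1$ and that for some $c>0$ and $s\ge\max\{p,2\}$
\begin{equation}\label{uc}
\tfrac12W(x,\xi)+\tfrac12W(x,\xi')-W\big(x,\tfrac{\xi+\xi'}2\big)\ge c\,|\xi-\xi'|^s(1+|\xi|^p+|\xi'|^p)^{1-\frac sp}.
\end{equation}
Then the minimizers $u_\e$ and $u_0$ satisfy
\begin{equation}\label{T3.b}
\big\langle\|u_\e-u_0\|_{L^p(D)}^s\big\rangle\le C\e^\alpha.
\end{equation}
Here $C$ also depends on $D$ and $f$, and in \eqref{T3.b} on $c$ and $s$.
\end{theorem}

Condition \eqref{uc} holds for $a(x)|\xi|^p$ with $s=\max\{p,2\}$. Thus \eqref{T3.b} applies to the $p$-Laplace equation and system for all $1<p<\infty$.

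Our last result shows that convexity cannot be replaced by quasiconvexity, even in the absence of randomness. We deduce it from a theorem of R\"uland and Tribuzio \cite{RT}.

\begin{proposition}\label{P2}
Let $d=p=2$ and $n=4$. There is a deterministic $\Z^2$-periodic integrand, quasiconvex in $\xi$ and satisfying \eqref{growth} for some $\lambda>0$, such that $L^\alpha(W^L_{Dir}(0)-W_{hom}(0))\to\infty$ for every $\alpha>0$.
\end{proposition}

\section{Auxiliary results}

The first lemma is deterministic. It says that a single cell carries only an algebraically small fraction of the energy of a large neighborhood.

\begin{lemma}\label{L2}
Let $W\in\Omega$. The following estimates hold for every minimizer if $p>1$, and along a suitable minimizing sequence if $p=1$.

\smallskip

{\sc Periodic problem}. Let $W$ be $L\Z^d$-periodic and $|\xi|\le1$. There is $\beta=\beta(d,n,p,\lambda)\in(0,1]$ such that in problem \eqref{per}, $u=\xi x+\phi$ satisfies
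\begin{equation}\label{L2.a}
e_z(u)\lesssim r^{-\beta}\sum_{|y-z|_\infty\le r}e_y(u)\qquad\mbox{for all $z$ and all integers }1\le r\le L.
\end{equation}
If $p=n=1$, we have in addition
\begin{equation}\label{L2.b}
e_z(u)\lesssim L.
\end{equation}

{\sc Dirichlet problem}. Let $D$ be a bounded Lipschitz domain, $L\ge1$, and let $f$ be Lipschitz on $\R^d$. In the problem of minimizing $\int_{LD}W(x,\nabla u)$ on $f+W_0^{1,p}(LD)$, with $u$ extended by $f$, we have
\begin{equation}\label{L2.c}
e_z(u)\lesssim L^{d-\beta}.
\end{equation}
Here $\beta$ also depends on $D$, and the constant on $D$ and $\sup|\nabla f|$.
\end{lemma}

The second lemma turns a stationary field into a competitor for the Dirichlet cell formula.

\begin{lemma}\label{L3}
Let $|\xi|\le1$ and $K\ge L+2R$. Let $\phi$ be a stationary $K\Z^d$-periodic field with mean zero in the $K$-periodized ensemble. Suppose that $u=\xi x+\phi$ satisfies $\expec{e_0(u)}\lesssim1$. Then
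$$
\expec{W^L_{Dir}(\xi)}\le\Expec{\int_{\square_0}W(x,\nabla u)}+C\big(L^{-d}\expec{e_0(u)^2}\big)^{\frac1{d+1}}.
$$
\end{lemma}

The last lemma is needed only for Theorem~\ref{T3}. It bounds from below the energy of a random function that stays close to a deterministic one. We fix an even smooth probability density $\rho$ supported in $B_{1/2}$, and for $r>\sqrt d$ we set $\eta_r:=\one_{[-\frac12,\frac12]^d}*r^{-d}\rho(\frac\cdot r)$. This is an even probability density supported in $B_r$, and
\begin{equation}\label{eta}
\sum_{z\in\Z^d}\eta_r(\cdot-z)=1,\qquad|\nabla^k\eta_r|\lesssim r^{-d-k}\quad(k=0,1,2).
\end{equation}

\begin{lemma}\label{L4}
Let $U$ be bounded and open, $r>\sqrt d$, $1\le\ell\le r$, and $U_r:=\{y\,|\,B_r(y)\subset U\}$. Let $u\in W^{1,p}(U)$ be random and $g\in W^{1,p}(U)$ deterministic. Then
$$
\int_{U_r}W_{hom}(\nabla g*\eta_r)\le\Expec{\int_UW(x,\nabla u)}+C\frac\ell r\Expec{\int_U\Big(1+|\nabla u|^p+|\nabla g|^p+\Big|\frac{u-g}{\ell}\Big|^p\Big)}.
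$$
\end{lemma}

\section{Proofs}

We use three elementary properties of the entropy. It is subadditive. The indicator of an event of probability $t$ has entropy at most $t(1+\log\frac1t)$, which is concave and increasing on $[0,1]$. A $\Z^n$-valued variable $Z$ has entropy at most $C(n)+\expec{|Z|}$, as one sees by comparing its law with the law proportional to $\exp(-|k|)$.

For integers $1\le m\le L$, we cut $[0,L)$ into $\lfloor L/m\rfloor$ intervals with integer lengths in $[m,2m)$. Their products form a partition $\mathcal P_m$ of $[0,L)^d$ into \emph{boxes}.

\bigskip

{\sc Proof of Lemma \ref{L1}}.

{\bf Step 1}. Proof of \eqref{SG}. Let $\zeta^y$ be the value of $\zeta$ after replacing $X_y$ by an independent copy. The Efron--Stein inequality \cite[Theorem 3.1]{BLM} bounds the variance of $\zeta$ by $\sum_y\expec{(\zeta^y-\zeta)_+^2}$. We use $u$ as a competitor for $\zeta^y$. By \eqref{growth} and $e_z(u)\ge1$ we obtain $\zeta^y-\zeta\le2\sum_ze_z(u)$, where the sum runs over the cells that meet $U$ and satisfy $|z-y|_\infty\le R$. This gives \eqref{SG}.

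\medskip

{\bf Step 2}. Construction of $X'$. This is the coupling of \cite{M}, applied conditionally on $Y$; we include the argument. Label the variables on which $Y$ depends as $X_1,\dots,X_N$, and call their law $\mu$. All other variables are left unchanged. Set
$$
\pi_i^y(x_1,\dots,x_i):=\mathbb P(Y=y\,|\,X_1=x_1,\dots,X_i=x_i),\qquad
f_i(x):=\frac{\pi_i^Y(X_1,\dots,X_{i-1},x)}{\pi_{i-1}^Y(X_1,\dots,X_{i-1})}.
$$
The denominator is almost surely positive. Given $Y,X_1,\dots,X_{i-1}$, the variable $X_i$ has law $f_i\mu$.

Using fresh randomness for each $i$, we put $X_i':=X_i$ with probability $\min\{1,1/f_i(X_i)\}$. Otherwise we draw $X_i'$ from the probability measure proportional to $(1-f_i)_+\mu$. The variables $X_1',\dots,X_{i-1}'$ are functions of $Y,X_1,\dots,X_{i-1}$ and of the randomness used before step $i$. Given all of these, $X_i$ still has law $f_i\mu$. Since $\int(f_i-1)_+d\mu=\int(1-f_i)_+d\mu$, the conditional law of $X_i'$ is
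$$
\min\{f_i,1\}\mu+(1-f_i)_+\mu=\mu.
$$
By induction on $i$, the family $X'$ has the law of $X$ and is independent of $Y$.

\medskip

{\bf Step 3}. Proof of \eqref{dec}. We have $\theta_i:=\mathbb P(X_i'\neq X_i\,|\,X)=(1-1/f_i(X_i))_+$. For $t>0$,
$$
t\Big(1-\frac1t\Big)_+^2\le2(t\log t-t+1).
$$
Indeed, the right side is non-negative, both sides vanish to first order at $t=1$, and for $t>1$ their second derivatives are $2t^{-3}\le2t^{-1}$. Hence
$$
\sum_i\expec{\theta_i^2}\le2\sum_i\Expec{\int f_i\log f_i\,d\mu}=2\Expec{\log\prod_if_i(X_i)}=2\Expec{\log\frac1{\pi_0^Y}}=2H(Y).
$$
On $\square_z$ the integrands $W'$ and $W$ agree unless $X_y'\ne X_y$ for some $y$ with $|y-z|_\infty\le R$. By \eqref{growth}, the left side of \eqref{dec} is therefore at most
$$
\Expec{\sum_{\square_z\subset Z}e_z(u)\sum_{|y-z|_\infty\le R}\theta_y},
$$
and the Cauchy--Schwarz inequality yields \eqref{dec}.

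\bigskip

{\sc Proof of Lemma \ref{L2}}.

{\bf Step 1}. Quasi-minimality. We write $u=f+\phi$, with $f(x)=\xi x$ in the periodic problem, and we denote by $J(\psi)$ the energy of $f+\psi$. If $p=1$, Ekeland's variational principle \cite{E} allows us to replace any admissible function by one of no larger energy such that
\begin{equation}\label{ek}
J(\phi)\le J(\psi)+\frac\lambda2\int|\nabla(\psi-\phi)|\qquad\mbox{for all admissible }\psi.
\end{equation}
We choose the minimizing sequence in this way, with $J(\phi)\le J(0)$. For $p>1$ minimizers satisfy \eqref{ek} without the last term. In both cases \eqref{growth} gives
\begin{equation}\label{qm}
\int_{\{\psi\ne\phi\}}|\nabla\phi|^p\lesssim\int_{\{\psi\neq\phi\}}(1+|\nabla\psi|^p)\qquad\mbox{for all admissible }\psi.
\end{equation}

\medskip

{\bf Step 2}. Hole filling. Fix $x$ and set $E(r):=\int_{B_r(x)}(1+|\nabla\phi|^p)$. We claim that for $r\le L/C$
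\begin{equation}\label{hf}
E(r)\le C\big(E(8r)-E(r)\big).
\end{equation}
Let $\chi$ be a cut-off function for $B_r(x)$ in $B_{2r}(x)$. We use \eqref{qm} with $\psi=\phi-\chi(\phi-c)$, whose gradient vanishes in $B_r(x)$.

In the periodic problem, and in the Dirichlet problem when $B_{2r}(x)\subset LD$, we let $c$ be the mean of $\phi$ on $B_{8r}(x)\setminus B_r(x)$. This annulus is connected because $d\ge2$, so \eqref{hf} follows from Poincar\'e's inequality. In the remaining case we take $c=0$. By the uniform exterior cone condition, $\phi$ then vanishes on a fixed fraction of the annulus, and Poincar\'e's inequality applies again.

From \eqref{hf} we obtain $E(r)\le\frac C{C+1}E(8r)$, and iteration gives \eqref{L2.a}. Together with $E(L)\lesssim L^d$ it also gives \eqref{L2.c}.

\medskip

{\bf Step 3}. Proof of \eqref{L2.b}. We normalize $\phi$ to have median zero on the torus, and set $h(k):=\int_{Q_L}(\phi-k)_+$ for $k\ge0$. Taking $\psi=\min\{\phi,k\}$ in \eqref{qm} gives $\int_{Q_L}|\nabla(\phi-k)_+|\lesssim|\{\phi>k\}|$. By the inequalities of H\"older and Sobolev,
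$$
h(k)\lesssim|\{\phi>k\}|^{1+\frac1d}=(-h'(k))^{1+\frac1d}\qquad\mbox{for a.~e.\ }k.
$$
So $h^{1/(d+1)}$ decreases at rate at least $1/C$ as long as it is positive. Since $h(0)\lesssim L^{d+1}$, we get $\phi\lesssim L$, and in the same way $-\phi\lesssim L$.

Now let $\chi$ be a cut-off function for $\square_z$ on scale one, and put $\psi=(1-\chi)\phi$. (We may assume $L\ge C$.) By convexity and \eqref{lip},
$$
W(x,\xi+\nabla\psi)\le(1-\chi)W(x,\nabla u)+\chi W(x,\xi)+C|\phi||\nabla\chi|.
$$
Thus \eqref{ek} yields $\lambda\int\chi|\nabla u|\le\frac\lambda2\int\chi|\nabla\phi|+CL$, which implies \eqref{L2.b}.

\bigskip

{\sc Proof of Lemma \ref{L3}}.

Since $K\ge L+2R$, the restriction of $W$ to $Q_L$ has the same law in the $K$-periodized ensemble as in the original one. We work in the former. Let $1\le\ell\le L$ be an integer. Let $\mathcal B$ be the family of boxes of $\mathcal P_\ell$ that touch $\partial Q_L$, and let $S$ be their union. Then $\#\mathcal B\lesssim(L/\ell)^{d-1}$ and $|S|\lesssim\ell L^{d-1}$.

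\medskip

{\bf Step 1}. Entropy of the boundary values. We write $\phi_P$ for the mean of $\phi$ on a box $P$. We fix $P_0\in\mathcal B$ and define, taking integer parts componentwise,
$$
Y:=\{Y_P\}_{P\in\mathcal B},\qquad Y_P:=\Big\lfloor\frac{\phi_P-\phi_{P_0}}{\ell}\Big\rfloor\in\Z^n.
$$
If $P$ and $P'$ share a face, Poincar\'e's inequality and stationarity give
$$
\expec{|Y_P-Y_{P'}|}\lesssim1+\Expec{\fint_{P\cup P'}|\nabla\phi|}\lesssim1.
$$
The family $\mathcal B$ is connected through common faces, and $Y$ is determined by its increments along a spanning tree. Each increment has bounded entropy, so that
\begin{equation}\label{L3.1}
H(Y)\lesssim(L/\ell)^{d-1}.
\end{equation}

\medskip

{\bf Step 2}. Averaging. Let $X'$ be given by Lemma~\ref{L1}, and set $\psi:=\expec{\phi-\phi_{P_0}\,|\,X'}$. Since $Y$ is independent of $X'$, we have $\expec{Y_P|X'}=\expec{Y_P}$. By stationarity, $\expec{\phi_P}=\expec{\phi_{P_0}}$, so that $|\expec{Y_P}|\lesssim1$. Hence $|\psi_P|\lesssim\ell$ for all $P\in\mathcal B$. By Poincar\'e's inequality on each box and by Jensen's inequality,
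\begin{equation}\label{L3.2}
\Expec{\int_S\Big(1+|\nabla\psi|^p+\Big|\frac\psi\ell\Big|^p\Big)}\lesssim\Expec{\int_S(1+|\nabla\phi|^p)}\lesssim\ell L^{d-1}.
\end{equation}
The integrand $W'$ is convex and is a function of $X'$. So Jensen's inequality, \eqref{dec} and \eqref{L3.1} give
\begin{eqnarray}
\Expec{\fint_{Q_L}W'(x,\xi+\nabla\psi)}&\le&\Expec{\fint_{Q_L}W'(x,\nabla u)}\label{L3.3}\\
&\le&\Expec{\int_{\square_0}W(x,\nabla u)}+C\Big(\Big(\frac L\ell\Big)^{d-1}L^{-d}\expec{e_0(u)^2}\Big)^{\frac12}.\nonumber
\end{eqnarray}

\medskip

{\bf Step 3}. Conclusion. Let $\chi:=\min\{1,\ell^{-1}{\rm dist}(\cdot,\partial Q_L)\}$, which equals one on $Q_L\setminus S$. We use $\chi\psi$ as a competitor in \eqref{dir} for the integrand $W'$, which has the law of $W$. With $\delta:=(L^{-d}\expec{e_0(u)^2})^{1/(d+1)}$, estimates \eqref{L3.2} and \eqref{L3.3} yield
$$
\expec{W^L_{Dir}(\xi)}\le\Expec{\int_{\square_0}W(x,\nabla u)}+C\frac\ell L+C\Big(\frac L\ell\Big)^{\frac{d-1}2}\delta^{\frac{d+1}2}.
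$$
If $\delta\ge1$ the lemma is trivial. Otherwise we choose $\ell=\lceil\delta L\rceil$, noting that $\delta L\ge1$ because $e_0(u)\ge1$.

\bigskip

{\sc Proof of Lemma \ref{L4}}.

{\bf Step 1}. Stationary competitors. If $\Psi$ is stationary and $\expec{\int_{\square_0}(|\Psi|^p+|\nabla\Psi|^p)}<\infty$, then
\begin{equation}\label{L4.1}
W_{hom}(\xi)\le\Expec{\int_{\square_0}W(x,\xi+\nabla\Psi)}.
\end{equation}
This follows by using $\min\{1,{\rm dist}(\cdot,\partial Q_L)\}\Psi$ in \eqref{dir} and letting $L\uparrow\infty$.

We may assume that the right side in the lemma is finite. Fix $y\in U_r$ and abbreviate $\eta:=\eta_r(\cdot-y)$ and $\xi_y:=(\nabla g*\eta_r)(y)$. To a compactly supported random field $h$ we associate the stationary field
$$
[h](X;x):=\sum_{z\in\Z^d}h(X_{\cdot+z};x-z).
$$
It satisfies $\expec{\int_{\square_0}[h]}=\expec{\int_{\R^d}h}$. With $\Psi:=[\eta u]$ we have
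$$
\xi_y+\nabla\Psi=[\eta\nabla u]+E_y,\qquad E_y:=[(u-g)\otimes\nabla\eta]+\big([g\otimes\nabla\eta]+\xi_y\big).
$$

\medskip

{\bf Step 2}. Estimate of the three terms. By \eqref{eta} we have $[\eta]=1$. Jensen's inequality thus gives
\begin{equation}\label{L4.2}
\Expec{\int_{\square_0}W(x,[\eta\nabla u])}\le\Expec{\int\eta\,W(x,\nabla u)},\qquad
\Expec{\int_{\square_0}|[\eta\nabla u]|^p}\le\Expec{\int\eta|\nabla u|^p}.
\end{equation}
We claim that
\begin{equation}\label{L4.3}
\Expec{\int_{\square_0}|E_y|^p}\lesssim r^{-p}\Expec{\fint_{B_r(y)}\big(|u-g|^p+|\nabla g|^p\big)}.
\end{equation}
For the first term in $E_y$ this follows from \eqref{eta} and H\"older's inequality. The field $[g\otimes\nabla\eta]$ is deterministic and periodic, with mean $-\xi_y$. Because $[\nabla^2\eta]=0$, its gradient is bounded by $[|\nabla g||\nabla\eta|]+[|g-c||\nabla^2\eta|]$ for any constant $c$. We take for $c$ the mean of $g$ on $B_r(y)$. Poincar\'e's inequalities on $\square_0$ and on $B_r(y)$ then give \eqref{L4.3}.

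We insert $\Psi$ into \eqref{L4.1}. By \eqref{lip} and Young's inequality,
$$
W(x,G+E_y)\le W(x,G)+C\frac\ell r\Big(1+|G|^p+\Big|\frac r\ell E_y\Big|^p\Big)\qquad\mbox{for }G=[\eta\nabla u].
$$
The lemma follows from \eqref{L4.2} and \eqref{L4.3} by integrating over $y\in U_r$.

\bigskip

{\sc Proof of Proposition \ref{P1}}.

For $M\ge1$, the integrand $M^{-p}W(x,M\,\cdot)$ again belongs to $\Omega$. We may therefore assume $|\xi|\le1$. We set $u:=\xi x+\phi$ and $e_z:=e_z(u)$. Comparison with $\phi=0$ and stationarity give
\begin{equation}\label{P.1}
L^{-d}\sum_ze_z\le A_0:=1+\frac2\lambda,\qquad\expec{e_z}\le A_0.
\end{equation}
In this proof all sums and integrals are taken on the torus.

Let $A\ge2^dA_0$ be a constant, to be fixed in Step 2. For dyadic $m\le L$, we call a box $P\in\mathcal P_m$ \emph{bad} if $\sum_{\square_z\subset P}e_z>A|P|$. Let $N_m$ be the union of the bad boxes and of the boxes that touch a bad box. We define
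$$
T_m:=L^{-d}\Expec{\sum_{\square_z\subset N_m}e_z}\le A_0,\qquad
V_m:=1+\sum_{k<m,\ k\ {\rm dyadic}}k^{d-\beta}\,T_k,
$$
with $\beta$ as in \eqref{L2.a}. The expected volume of the bad boxes is at most $A^{-1}T_mL^d$. Hence
\begin{equation}\label{P.2}
\expec{|N_m|}\le6^dA^{-1}T_mL^d.
\end{equation}

\medskip

{\bf Step 1}. Entropy of the bad set. Let $Y$ be the family of bad boxes in $\mathcal P_m$. There are at most $(L/m)^d$ boxes, and the expected proportion of bad ones is at most $2^dT_m/A\le T_m/A_0$. By subadditivity and concavity,
\begin{equation}\label{P.3}
H(Y)\le\Big(\frac Lm\Big)^d\,T_m\Big(1+\log\frac{A_0}{T_m}\Big).
\end{equation}

\medskip

{\bf Step 2}. Averaging out the bad set. We claim that for $A=A(d,p,\lambda)$ large enough
\begin{equation}\label{P.4}
T_mL^d\lesssim H(Y)^{\frac12}\Expec{\sum_{\square_z\not\subset N_m}e_z^2}^{\frac12}.
\end{equation}
Write $N=N_m$. Let $X'$ be given by Lemma~\ref{L1}, and set $v:=\expec{u|X'}$. The function $v-\xi x$ is periodic, and $W'$ has the law of $W$. Therefore
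\begin{equation}\label{P.5}
\Expec{\int W(x,\nabla u)}=L^d\expec{W^L_{hom}(\xi)}\le\Expec{\int W'(x,\nabla v)}.
\end{equation}
We split
$$
\nabla v=G+B,\qquad G:=\expec{\one_{N^c}\nabla u\,|\,X'},\qquad B:=\expec{\one_N\nabla u\,|\,X'}.
$$
By Jensen's inequality and $W'(x,0)\le1$,
\begin{equation}\label{P.6}
\Expec{\int W'(x,G)}\le\Expec{\int_{N^c}W'(x,\nabla u)}+\expec{|N|}.
\end{equation}

The main point is that $B$ is small. Since $N$ is a function of $Y$, it is independent of $X'$. So the conditional probability of $\{\square_z\subset N\}$ given $X'$ is the deterministic number $t_z:=\mathbb P(\square_z\subset N)$. The conditional H\"older inequality gives
$$
\Expec{\int_{\square_z}|B|^p}\le t_z^{p-1}\expec{e_z\one_{\{\square_z\subset N\}}}.
$$
We also have $\expec{\int_{\square_z}(1+|G|^p+|B|^p)}\le A_0$ by \eqref{P.1}. We now use \eqref{lip}, H\"older's inequality on each cell and in probability, H\"older's inequality in $z$, and \eqref{P.2}:
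\begin{eqnarray}
\Expec{\int|W'(x,G+B)-W'(x,G)|}&\le&C\sum_zt_z^{1-\frac1p}\expec{e_z\one_{\{\square_z\subset N\}}}^{\frac1p}\nonumber\\
&\le&C\expec{|N|}^{1-\frac1p}(T_mL^d)^{\frac1p}\ \le\ CA^{\frac1p-1}T_mL^d.\label{P.7}
\end{eqnarray}
Here $C$ does not depend on $A$. The combination of \eqref{P.5}, \eqref{P.6}, \eqref{P.7} and \eqref{P.2} yields
$$
\Expec{\int_NW(x,\nabla u)}\le\Expec{\int_{N^c}\big(W'(x,\nabla u)-W(x,\nabla u)\big)}+CA^{\frac1p-1}T_mL^d.
$$
By \eqref{growth} and \eqref{P.2}, the left side is at least $\lambda(1-6^dA^{-1})T_mL^d$. Since $p>1$, we can fix $A$ so large that the last term is absorbed. Then \eqref{P.4} follows from \eqref{dec} with $Z=N^c$.

\medskip

{\bf Step 3}. Hole filling outside the bad set. Suppose that $\square_z\not\subset N_k$. Then the box of $\mathcal P_k$ containing $\square_z$ and all boxes touching it are good. They contain every cell $\square_y$ with $|y-z|_\infty\le k$. So \eqref{L2.a} gives $e_z\lesssim k^{d-\beta}$.

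For a cell $\square_z\not\subset N_m$, we apply this with the smallest dyadic $k\le m$ such that $\square_z\not\subset N_k$. Either $k=1$, or $\square_z\subset N_{k/2}$. Hence, for $2\le q\le3$,
\begin{equation}\label{P.8}
L^{-d}\Expec{\sum_{\square_z\not\subset N_m}e_z^q}\lesssim1+\sum_{k<m,\ k\ {\rm dyadic}}k^{(d-\beta)(q-1)}\,T_k.
\end{equation}
For $q=2$ the right side is $V_m$.

\medskip

{\bf Step 4}. Conclusion. Inserting \eqref{P.3} and \eqref{P.8} with $q=2$ into \eqref{P.4}, we find, whenever $T_m>0$,
$$
T_m\lesssim V_m\,m^{-d}\Big(1+\log\frac{A_0}{T_m}\Big).
$$
Distinguishing the cases $T_m\le m^{-d}$ and $T_m>m^{-d}$, we deduce $T_m\lesssim V_m\,m^{-d}\log(2m)$. Therefore
$$
V_{2m}=V_m+m^{d-\beta}T_m\le\big(1+Cm^{-\beta}\log(2m)\big)V_m.
$$
The product of these factors over all dyadic $m$ converges, and $V_1=1$. So $V_m\lesssim1$ and
\begin{equation}\label{P.9}
T_m\lesssim m^{-d}\log(2m).
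\end{equation}
Finally, take the dyadic $m$ with $L/2<m\le L$. Then $\mathcal P_m$ consists of a single box, which is not bad by \eqref{P.1}. Thus $N_m=\emptyset$, and by stationarity the left side of \eqref{P.8} equals $\expec{e_0^q}$. For $q:=2+\frac\beta d$ we have $(d-\beta)(q-1)<d$, so the right side of \eqref{P.8} is bounded because of \eqref{P.9}.

\bigskip

{\sc Proof of Theorems \ref{T1} and \ref{T2}}.

As before, we may assume $|\xi|\le1$. We may also assume $L\ge C$. We set $\gamma:=d$ if $p>1$, $\gamma:=d-1$ if $p=n=1$, and $\gamma:=\beta$ otherwise.

\medskip

{\bf Step 1}. For each $K$, the $K$-periodized ensemble admits a stationary periodic field $\phi$ with mean zero such that $u=\xi x+\phi$ satisfies
\begin{equation}\label{T.1}
\fint_{Q_K}W(x,\nabla u)\le W^K_{hom}(\xi)+K^{-d},\qquad\expec{e_0(u)}\lesssim1,\qquad\expec{e_0(u)^2}\lesssim K^{d-\gamma}.
\end{equation}
For $p>1$ this is Proposition~\ref{P1}. For $p=1$, Lemma~\ref{L2} shows that the infimum \eqref{per} does not change if it is restricted to the convex set of functions $\phi$ with mean zero and $\max_ze_z(\xi x+\phi)\le CK^{d-\gamma}$. Let $\tilde\phi(X)$ be the first member of a dense sequence in this set that satisfies the first inequality in \eqref{T.1}. By convexity, the stationary field
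$$
\phi(X;x):=K^{-d}\sum_{z\in\Z^d\cap[0,K)^d}\tilde\phi(X_{\cdot+z};x-z)
$$
belongs to the same set and satisfies the same inequality. The second bound in \eqref{T.1} follows from \eqref{growth} and stationarity, and the third from $e_0(u)^2\lesssim K^{d-\gamma}e_0(u)$.

\medskip

{\bf Step 2}. Random error. We apply \eqref{SG} to $\zeta=L^dW^L_{hom}(\xi)$ and use \eqref{T.1} with $K=L$. This shows that the variance of $W^L_{hom}(\xi)$ is at most $CL^{-2d}L^dL^{d-\gamma}=CL^{-\gamma}$.

\medskip

{\bf Step 3}. Systematic error. We omit the argument $\xi$. Let $L+2R\le K\le3L$. Lemma~\ref{L3} and \eqref{T.1} give
\begin{equation}\label{T.2}
\expec{W^L_{Dir}}\le\expec{W^K_{hom}}+CL^{-\frac\gamma{d+1}}.
\end{equation}
Conversely, a competitor in \eqref{dir}, extended by zero to $Q_{L+2R}$, is a periodic competitor. Hence
\begin{equation}\label{T.3}
\expec{W^{L+2R}_{hom}}\le\expec{W^L_{Dir}}+CL^{-1}.
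\end{equation}
We use \eqref{T.2} with $K=2L+2R$, and \eqref{T.3} with $2L$ in place of $L$:
$$
\expec{W^L_{Dir}}\le\expec{W^{2L}_{Dir}}+CL^{-\frac\gamma{d+1}}.
$$
Summation over the scales $2^jL$ gives $0\le\expec{W^L_{Dir}}-W_{hom}\lesssim L^{-\gamma/(d+1)}$. The bound for the periodic formula now follows from \eqref{T.3} and from \eqref{T.2} with $K=L+2R$.

\bigskip

{\sc Proof of Theorem \ref{T3}}.

In this proof constants may depend on $D$ and $f$, and $\e$ is small. With $\beta$ as in \eqref{L2.c}, we set
$$
L:=\e^{-1},\qquad\delta:=\e^{\frac\beta{d+3}},\qquad t:=\delta^{\frac12},\qquad\ell:=\lceil\delta L\rceil,\qquad r:=tL.
$$
The rescaled kernel $\eta:=L^d\eta_r(L\,\cdot)$ is supported in $B_t$. We denote by $D^t$ the open $t$-neighborhood of $D$. Functions in $W^{1,p}_0(D)$ are extended by zero.

\medskip

{\bf Step 1}. Smoothing with boundary values. Since $D$ is Lipschitz, there is a vector field $b\in C^\infty_c(\R^d;\R^d)$, transversal to $\partial D$, such that for small $t$ the diffeomorphism $\Theta(x):=x+tb(x)$ maps the complement of $D$ into the complement of $D^{2t}$. It is obtained by gluing the vertical directions of the local graph charts and multiplying by a large constant.

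For $\phi\in W^{1,p}_0(D)$ with $\|\nabla\phi\|_{L^p}\lesssim1$ we set $\tilde\phi:=(\phi*\eta)\circ\Theta$. This function vanishes within distance $t/2$ of the complement of $D$, and
\begin{equation}\label{B.1}
\Big|I_0(f+\tilde\phi)-\int_{D^t}W_{hom}(\nabla(f+\phi)*\eta)\Big|\lesssim t,\qquad\|\nabla^2\tilde\phi\|_{L^p}\lesssim t^{-1}.
\end{equation}
The first bound follows from \eqref{lip} and the change of variables $\Theta$, since $|\nabla\Theta-{\rm id}|\lesssim t$ and $f\in C^2_c$. Note that $\Theta(D)\setminus D^t$ has measure at most $Ct$ and that $\phi*\eta$ vanishes there.

\medskip

{\bf Step 2}. Upper bound. Take $\phi$ with $I_0(f+\phi)\le m_0+t$ and put $v:=f+\tilde\phi$. By \eqref{B.1} and Jensen's inequality, $I_0(v)\le m_0+Ct$.

Consider the cubes $Q$ of the grid $\e\ell\Z^d$ that are contained in $D$, and let $\xi_Q:=\fint_Q\nabla v$. By Poincar\'e's inequality, $\sum_Q\int_Q|\nabla v-\xi_Q|^p\lesssim(\delta/t)^p=t^p$. The rest of $D$ lies within distance $C\delta\le t/2$ of $\partial D$, where $v=f$. On each $Q$ we add to $v$ a rescaled almost minimizer of the corresponding problem \eqref{dir} with slope $\xi_Q$. By \eqref{lip}, Theorems~\ref{T1} and~\ref{T2}, and Jensen's inequality,
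\begin{equation}\label{B.2}
\expec{m_\e}\le\sum_Q|Q|\expec{W^\ell_{Dir}(\xi_Q)}+Ct\le m_0+Ct+C\ell^{-\frac\gamma{d+1}}.
\end{equation}

\medskip

{\bf Step 3}. Lower bound. Let $f+\phi_\e$ be a measurable almost minimizer, with $I_\e(f+\phi_\e)\le m_\e+\e^d$, such that $u:=L(f+\phi_\e)(\cdot/L)$ satisfies \eqref{L2.c}. Under \eqref{uc} we take the minimizer $u_\e$ itself. We claim that
\begin{equation}\label{B.3}
\expec{I_0(f+\tilde\phi_\e)}\le\expec{m_\e}+Ct.
\end{equation}
Let $U:=LD^{2t}$. Summing over the cells that meet $U$, we have $\sum_ze_z(u)\lesssim L^d$, and hence
\begin{equation}\label{B.4}
\sum_ze_z(u)^2\lesssim L^{2d-\beta}.
\end{equation}
Let $Y$ be the family of integer parts of $\ell^{-1}\fint_Pu$, where $P$ runs over the cubes of the grid $\ell\Z^d$ that meet $U$. It has at most $C\delta^{-d}$ entries, each taking at most $\delta^{-C}$ values. So $H(Y)\lesssim\delta^{-d-1}$. With $X'$ from Lemma~\ref{L1}, \eqref{B.4} and the choice of $\delta$ give
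\begin{equation}\label{B.5}
\Expec{\int_UW'(x,\nabla u)}\le\Expec{\int_UW(x,\nabla u)}+C\delta L^d\le L^d\big(\expec{m_\e}+Ct\big).
\end{equation}

Fix a value $y$ of $Y$ that has positive probability, and let $g$ be any realization of $u$ for which $Y=y$. By Poincar\'e's inequality, $\int_U|u-g|^p\lesssim\ell^pL^d$ on the event $\{Y=y\}$. Conditionally on this event, $X'$ still has the law of $X$. We may thus apply Lemma~\ref{L4} to $g$ and to $\expec{u\,|\,X',Y=y}$, viewed as a function of $X'$. Together with Jensen's inequality, this gives
$$
\int_{U_r}W_{hom}(\nabla g*\eta_r)\le\Expec{\int_UW'(x,\nabla u)\,\Big|\,Y=y}+CtL^d.
$$
We average over the realizations $g$ and the values $y$. Since $U_r\supset LD^t$, the claim \eqref{B.3} follows from \eqref{B.5} and \eqref{B.1}.

\medskip

{\bf Step 4}. Conclusion. Since $I_0(f+\tilde\phi_\e)\ge m_0$, estimates \eqref{B.2} and \eqref{B.3} imply, for some $\alpha>0$,
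\begin{equation}\label{B.6}
|\expec{m_\e}-m_0|+\expec{I_0(f+\tilde\phi_\e)-m_0}\lesssim\e^\alpha.
\end{equation}
By \eqref{SG} and \eqref{B.4}, the variance of $m_\e$ is at most $C\e^\beta$. This proves \eqref{T3.a}.

Now assume \eqref{uc}. For two fields $F$ and $F'$, H\"older's inequality gives
\begin{equation}\label{B.7}
\fint|F-F'|^sh^{1-\frac sp}\ge\Big(\fint|F-F'|^p\Big)^{\frac sp}\Big(\fint h\Big)^{1-\frac sp},\qquad h:=1+|F|^p+|F'|^p.
\end{equation}
We apply this to $F=\xi+\nabla\phi$ and $F'=\xi'+\nabla\phi'$, where $\phi$ and $\phi'$ are the minimizers in \eqref{dir}, and use $\frac12(\phi+\phi')$ as a competitor for the slope $\frac12(\xi+\xi')$. Since $\fint|F-F'|^p\ge|\xi-\xi'|^p$, we see that $W^L_{Dir}$, and hence $W_{hom}$, satisfies \eqref{uc} with a smaller constant. Using \eqref{B.7} once more, now on $D$, we obtain
$$
\|\nabla(f+\tilde\phi_\e-u_0)\|_{L^p(D)}^s\lesssim I_0(f+\tilde\phi_\e)-m_0.
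$$
Since $\|\tilde\phi_\e-\phi_\e\|_{L^p}\lesssim t$, estimate \eqref{T3.b} follows from \eqref{B.6} and Poincar\'e's inequality.

\bigskip

{\sc Proof of Proposition \ref{P2}}.

Let $A_1,\dots,A_4$ be the matrices $\pm{\rm diag}(1,3)$ and $\pm{\rm diag}(3,-1)$, which form the Tartar square. Set
$$
\mathcal E(\e):=\inf\Big\{\int_{Q_1}|\nabla v-\chi|^2+\e|D\chi|(Q_1)\ \Big|\ v\in H^1_0(Q_1;\R^2),\ \chi\in BV(Q_1;\{A_1,\dots,A_4\})\Big\}.
$$
The main theorem of \cite{RT} implies that $\mathcal E(\e)\to0$ as $\e\downarrow0$, while $\e^{-\alpha}\mathcal E(\e)\to\infty$ for every $\alpha>0$. We produce the interfacial term with two additional components.

Let $\sigma$ be the distance to $\Z$ and $b(x):=(\sigma(x_1),\sigma(x_2))$. On each square $S$ of the grid $\frac12\Z^2$, the matrix $\nabla b$ is constant and of the form ${\rm diag}(\pm1,\pm1)$. For $F,G\in\R^{2\times2}$ we set
$$
V(x,(F,G)):=\min_{j\in\{1,2,3,4\}}\big(|F-A_j|^2+|G-j\nabla b(x)|^2\big),
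$$
and we define $V^L:=V^L_{Dir}(0)$ as in \eqref{dir}.

\medskip

{\bf Step 1}. We claim that $V^L\gtrsim\mathcal E(1/L)$. Given $(v,w)\in H^1_0(Q_L;\R^4)$, let $j(x)$ be the least optimal index, and put $E:=\nabla w-j\nabla b$. Since $\nabla w$ is curl-free,
\begin{equation}\label{C.1}
\partial_2\big(j\sigma'(x_1)\big)=\partial_1E_{12}-\partial_2E_{11},\qquad\partial_1\big(j\sigma'(x_2)\big)=\partial_2E_{21}-\partial_1E_{22}.
\end{equation}
Let $\theta_S$ be the translates to the squares $S$ of a fixed test function of integral one, and set $t_S:=\int j\theta_S$. By \eqref{C.1} and Ne\v cas' inequality,
$$
\|j-t_S\|_{L^2(S)}\lesssim\|\nabla j\|_{H^{-1}(S)}\lesssim\|E\|_{L^2(S)}.
$$
If $S'$ lies directly above $S$, then $\sigma'(x_1)$ is constant on the rectangle $S\cup S'$, and $\theta_S-\theta_{S'}$ is the $x_2$-derivative of a test function on this rectangle. So \eqref{C.1} gives $|t_S-t_{S'}|\lesssim\|E\|_{L^2(S\cup S')}$. The same holds for horizontal neighbors.

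Both estimates persist if $t_S$ is replaced by the nearest element $j_S$ of $\{1,2,3,4\}$, because $|j_S-t_S|\le|j(x)-t_S|$ for all $x$. The function $\chi$ that equals $A_{j_S}$ on $S$ therefore satisfies
$$
\int_{Q_L}|\nabla v-\chi|^2+|D\chi|(Q_L)\lesssim\int_{Q_L}V(x,(\nabla v,\nabla w)).
$$
The claim follows by rescaling.

\medskip

{\bf Step 2}. We claim that $V^L\to0$. Let $\kappa>0$. Since $\mathcal E(\e)\to0$, there are $v\in H^1_0(Q_1;\R^2)$ and an index function $j$ with $\int_{Q_1}|\nabla v-A_j|^2\le\kappa$. Choose $h\in C^\infty_c(Q_1)$ with $\int_{Q_1}|h-j|^2\le\kappa$. The competitor $(Lv(\cdot/L),h(\cdot/L)b)$ shows that $\limsup_LV^L\lesssim\kappa$.

\medskip

{\bf Step 3}. Conclusion. By the relaxation theorem \cite[Chapter 9]{D}, applied on each square, $V^L$ does not change if $V(x,\cdot)$ is replaced by its quasiconvex envelope. This envelope lies between $\frac12|\xi|^2-C$ and $2|\xi|^2+C$. After adding a constant and multiplying by another, it satisfies \eqref{growth}. By Steps 1 and 2, the resulting integrand $W$ obeys $W^L_{Dir}(0)-W_{hom}(0)\gtrsim\mathcal E(1/L)$.

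\end{document}
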